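\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{mathtools,amssymb,microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}

\newcommand{\G}{\mathrm{G}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
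\newcommand{\hook}{\mathbin{\lrcorner}}

\title{Nearly Parallel \texorpdfstring{$\G_2$}{G2}-Structures without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact nearly parallel $\G_2$-manifolds with trivial isometry group. Their universal covers have no Killing fields and realise infinitely many homotopy types, and the corresponding cones have holonomy $\Spin(7)$. The examples come from a general surgery for Einstein manifolds with a free circle action and a reflection: the circles are collapsed, and the fixed set of the reflection is replaced by a bundle of Atiyah--Hitchin manifolds. We prove that in dimension seven this surgery preserves a Killing spinor, and apply it to a Sasaki-Einstein manifold built from the quintic del Pezzo surface.
\end{abstract}

\subjclass{Primary 53C25; Secondary 53C26, 53C27, 53C29}

\maketitle

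\section*{Introduction}

A positive three-form $\varphi$ on a seven-manifold determines a metric $g$ and a Hodge star operator. After scaling, it is a \emph{nearly parallel} $\G_2$-structure if $d\varphi=4\,{\star\varphi}$. The metrics arising in this way are those with a real Killing spinor, and they satisfy $\Ric=6g$ \cite{fkms}. Their Riemannian cones have holonomy inside $\Spin(7)$. A compact simply connected example is either Sasaki-Einstein or \emph{proper}, meaning that the holonomy of the cone is all of $\Spin(7)$ \cite{bar}.

Every published construction of such manifolds produces continuous symmetry. A Sasaki-Einstein metric always has its Reeb field. The proper examples in the literature are the homogeneous spaces and squashed $3$-Sasaki manifolds of \cite{fkms}, and the cohomogeneity-one structure on the Berger space recently found by Salamon \& Singhal \cite{salamon-singhal}. All of these are invariant under $\SU(2)$ or $\SO(3)$. Many have a three-torus of automorphisms, which is the starting point for the study of $T^3$-invariant structures by Russo \& Swann \cite{russo-swann}. This raises the question of whether symmetry is forced by the equations, as it is in the Sasaki case, or is only a feature of the known methods. We show that it is not forced.

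\begin{theorem*}
There is a sequence of compact nearly parallel $\G_2$-manifolds $M_k$, with fundamental group $\bZ_2$ and universal covers $\tM_k$, that has the following properties.
\begin{enumerate}
\item The only non-trivial isometry of $\tM_k$ is the deck transformation. Thus $\tM_k$ has no Killing fields, and the isometry group of $M_k$ is trivial.
\item The cones over $M_k$ and $\tM_k$ have holonomy $\Spin(7)$.
\item The metric of $M_k$ has no infinitesimal Einstein deformations.
\item The manifolds $\tM_k$ realise infinitely many homotopy types.
\end{enumerate}
\end{theorem*}

We start from an Einstein manifold $P$ with an action of $\Or(2)$, such that $\SO(2)$ acts freely and the reflections have fixed sets of codimension four. The quotient of $P$ by a large dihedral subgroup is an orbifold with short circle fibres. We remove its singular set, change the Euler class of the circle bundle, and insert a bundle of Atiyah--Hitchin manifolds. Under a non-degeneracy condition on $P$, the result carries an Einstein metric (Theorem~\ref{thm:einstein}). This step works in all dimensions $n\geq5$, and the circle symmetry does not survive it.

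Two further steps are needed in dimension seven. Killing spinors can be lost under deformations of Einstein metrics \cite{van-coevering}, so we have to prove that the new metrics still have one. We do this with a spectral argument for the Dirac operator on spinor-valued one-forms (Theorem~\ref{thm:g2}). We also need a suitable~$P$. Ours is a circle bundle over the product of $\CP^1$ with the quintic del Pezzo surface. Its metric is not explicit, and we prove non-degeneracy by eigenvalue estimates and vanishing theorems.

The idea that the Atiyah--Hitchin manifold \cite{atiyah-hitchin} resolves the fixed set of an involution reversing a small circle comes from M-theory, see Sen \cite{sen}. Foscolo \cite{foscolo} used it to construct collapsing metrics on the K3 surface. Related constructions of metrics with holonomy $\G_2$ are the gluing of Eguchi--Hanson bundles by Joyce \& Karigiannis \cite{joyce-karigiannis} and the collapsed circle bundles of Foscolo, Haskins \& Nordstr\"om \cite{fhn}. In positive scalar curvature, a precedent with symmetry is Hitchin's sequence of self-dual Einstein orbifolds \cite{hitchin-einstein}, which has the Atiyah--Hitchin metric as a limit and gives smooth $3$-Sasaki manifolds \cite{gwz}. The link between Einstein deformations and spinor-valued one-forms is due to Wang \cite{wang}.

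Section~\ref{sec:surgery} describes the surgery and the approximate solutions. Section~\ref{sec:linear} gives uniform estimates for the linearised equations. In Section~\ref{sec:einstein} we solve the Einstein equation and find the Killing spinor. The examples are constructed in Section~\ref{sec:examples}, where we also determine their isometries and prove the theorem above.

\section{Circle symmetry and surgery}
\label{sec:surgery}

We write $\Delta=\nabla^*\nabla+q(R)$ for the standard Laplacian on tensors and spinor-valued tensors \cite{semmelmann-weingart}. It is the Hodge Laplacian on forms and the Lichnerowicz Laplacian on symmetric two-tensors, and it commutes with parallel bundle maps.

Let $(P,g_0)$ be a compact connected manifold of dimension $n\geq5$ with $\Ric=(n-1)g_0$. Suppose that $\Or(2)$ acts isometrically and that $\SO(2)$ acts freely, with generator $U$ of period $2\pi$. Put $B=P/\SO(2)$. Then
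\[
g_0=g_B+f^2\theta^2,
\]
where $\theta$ is a connection form and $f=|U|$. All reflections in $\Or(2)$ induce the same involution $\sigma$ of~$B$. Let $L$ be its fixed set, $N$ the normal bundle of $L$, and $r$ the distance to~$L$. We will use two assumptions.
\begin{itemize}
\item[(A1)] $L$ is non-empty and of codimension three, $N$ is oriented, and the image of its Thom class in $H^3(B,\bZ)$ is zero.
\item[(A2)] $\Delta-2(n-1)$ is injective on the $\Or(2)$-invariant one-forms and symmetric two-tensors of $P$.
\end{itemize}

\subsection{The Atiyah--Hitchin manifold}

Consider the circle bundle
\[
E=\{(x,w)\in\bR^3\times\bR^3: x\neq0,\ w\perp x,\ |w|=1\}\longrightarrow\bR^3\setminus\{0\},
\]
with connection form $\vartheta_0$ pulled back from the Levi-Civita connection of $S^2$. It has an action of $\SO(3)$ and commuting involutions $\sigma(x,w)=(-x,-w)$ and $\iota(x,w)=(x,-w)$.

Let $X$ be the double cover of the moduli space of centred two-monopoles. We need the following facts from \cite{atiyah-hitchin,gibbons-manton}. The four-manifold $X$ is simply connected and has a complete, non-flat metric $g_X$ invariant under $\SO(3)\times\langle\iota\rangle$. The involution $\iota$ is free, and $X/\iota$ is hyperK\"ahler. On $X/\iota$ the group $\SO(3)$ has principal isotropy $\bZ_2\times\bZ_2$ and a single singular orbit, which is of codimension two. Outside a compact set, $X$ is equivariantly identified with the end of $E/\sigma$, and
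\begin{equation}
\label{eq:ah}
g_X=\bigl(1-|x|^{-1}\bigr)|dx|^2+\bigl(1-|x|^{-1}\bigr)^{-1}\vartheta_0^2
\end{equation}
up to terms that decay exponentially with all derivatives. In particular, the curvature is $O(|x|^{-3})$. We orient $X$ so that the K\"ahler forms are self-dual. We give $X/\iota$ the \emph{hyperK\"ahler spin structure}, whose positive spinor bundle is trivialised by parallel spinors.

\subsection{The manifolds}

Assume (A1). A \emph{Real line bundle} is a Hermitian line bundle with an antilinear isometric involution covering~$\sigma$. Fix a reflection $s\in\Or(2)$. It makes $P$ the unit circle bundle of a Real line bundle, which we also call~$P$. Identify a neighbourhood of $L$ with a disc bundle in $N$ by the exponential map. Off the zero section, the oriented planes $\cT_v=v^\perp\subset N$ form a Real line bundle $\cT$, with involution $(v,w)\mapsto(-v,-w)$. It has degree two on the spheres linking $L$, and it inherits a connection from~$N$.

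\begin{lemma}
\label{lem:bundle}
There is a Real line bundle $Q_0$ on $B\setminus L$ that near $L$ is isomorphic to $\cT\otimes\ell_0$, for some real line bundle $\ell_0$ on $L$.
\end{lemma}

\begin{proof}
By (A1) and the exact sequence of the pair $(B,B\setminus L)$, there is a line bundle $\Lambda$ on $B\setminus L$ of degree one on each linking sphere. Put
\begin{equation}
\label{eq:Q0}
Q_0=\Lambda\otimes\sigma^*\overline{\Lambda},
\end{equation}
with the involution that exchanges the factors. Then $Q_0\otimes\cT^{-1}$ has degree zero on the fibres of the sphere bundle of $N$. Choose a $\sigma$-invariant unitary connection on it, and on each fibre add the unique coexact one-form that makes it flat. The fibrewise parallel sections form a complex line bundle on $L$ with an antilinear involution. Take $\ell_0$ to be its fixed part.
\end{proof}

Fix a $\sigma$-invariant unitary connection on $Q_0$ that agrees near $L$ with that of $\cT\otimes\ell_0$. For a large integer $k$, put
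\[
\eps=1/k,\qquad Q_k=Q_0\otimes P^{k},
\]
and let $\vartheta_k$ be the connection form on the circle bundle $S(Q_k)$. The restriction of $P$ to $L$ is the complexification of a flat real line bundle. By radial parallel transport we therefore have, near $L$,
\begin{equation}
\label{eq:near-L}
Q_k\cong\cT\otimes\ell_k,\qquad \vartheta_k=\vartheta_0+kb.
\end{equation}
Here $\ell_k$ is a real line bundle on $L$, the form $\vartheta_0$ is the connection of $\cT\otimes\ell_k$, and $b$ is a fixed smooth one-form that vanishes at the points of~$L$.

The frames of $N$ and $\ell_k$ form a principal $\SO(3)\times\bZ_2$-bundle over $L$ with a connection. Let $\cX_k\to L$ be the associated bundle with fibre $X$. Writing $y$ for points of $L$, consider the metrics
\[
g^{\mathrm{out}}=g_B+\eps^2f^2\vartheta_k^2\quad\text{on }S(Q_k)/\sigma,\qquad
g^{\mathrm{in}}=g_L+\eps^2f(y)^2g_X\quad\text{on }\cX_k.
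\]
Fix $R_0$ large and $r_0$ small. By \eqref{eq:near-L}, the substitution $v=\eps f(y)x$ identifies a region of $\cX_k$ with the region $R_0\eps<r<r_0$ of $S(Q_k)/\sigma$. Let $\tM_k$ be the closed manifold obtained by gluing the \emph{inner part} $r<r_0$ of $\cX_k$ to the \emph{outer part} $r>R_0\eps$ of $S(Q_k)/\sigma$. The involution $\iota$ extends over the outer part as multiplication by $-1$ in $Q_k$. It acts freely, and we put $M_k=\tM_k/\iota$.

\begin{lemma}
\label{lem:pi1}
If $B$ is simply connected, then so is $\tM_k$.
\end{lemma}

\begin{proof}
As $X$ is simply connected with connected end, van Kampen's theorem shows that $\pi_1(\tM_k)$ is a quotient of the fundamental group of the outer part. Since $B\setminus L$ is simply connected, that group is generated by a circle fibre and a loop lying over half a great circle of a linking sphere. Both can be taken inside one copy of~$X$.
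\end{proof}

The tangent bundles of $P$ and $S(Q_k)$ are both pull-backs of $TB\oplus\bR$. Away from $L$, we may thus regard $\Or(2)$-invariant tensors on $P$ as tensors on the outer part of $M_k$ that are constant along the circles. The next lemma extends this to spinors.

\begin{lemma}
\label{lem:spin}
Suppose $n=7$, that $L$ has codimension three, and that $g_0$ comes from an $\Or(2)$-invariant $\G_2$-structure. Then $N$ has an orientation, which we call \emph{adapted}, with the following property. If \textup{(A1)} holds for this orientation, then $M_k$ has a spin structure that is induced by that of $P$ on the outer part and is the hyperK\"ahler one on each fibre $X/\iota$.
\end{lemma}

\begin{proof}
The horizontal lifts of the $\partial/\partial x^i$ and the vertical generator frame $E$. On this framing $\iota$ acts as $1$ and $\sigma$ as $-1$. By \eqref{eq:ah}, the Levi-Civita connection form in the normalised framing is $O(|x|^{-2})$. Far out, parallel transport along paths of length $O(|x|)$ is therefore close to the identity. Such paths include the fibres, which generate $\pi_1(E)$, and paths from $p$ to $\sigma p$ and to $\iota p$. Since $X/\iota$ has parallel positive spinors, this determines its spin structure at infinity. It is that of the framing, with $\iota$ lifted to $1\in\Spin(4)$, and $\sigma$ lifted to the element $z$ that covers $-1$ and fixes the positive spinors.

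The $\G_2$-structure gives an $\Or(2)$-equivariant spin structure on $P$, and so a $\sigma$-equivariant spin structure on $TB\oplus\bR$. Over $L$, the involution $\sigma$ acts by one of the two lifts of $-1\in\SO(N\oplus\bR)$. Reversing the orientation of a fibre of $N$ exchanges positive and negative spinors. So there is exactly one orientation of $N$ for which this lift is~$z$.

Pull this spin structure back to $S(Q_k)$ and divide by $\sigma$ and $\iota$. On the end of each fibre $X/\iota$ we obtain the hyperK\"ahler spin structure. A spin structure extends over a submanifold of codimension two if it extends over the normal discs. Applying this to the union of the singular $\SO(3)$-orbits gives the result.
\end{proof}

\subsection{Approximate solutions}

Put $\rho=r$ on the outer part and $\rho=R_0\eps$ elsewhere. For a tensor $a$, we write $a=O(t)$ if $|\nabla^ja|\leq C_jt\rho^{-j}$ for all~$j$. Constants are always independent of~$k$.

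On a ball of radius comparable to $r$ in $B\setminus L$, the connection of $Q_0$ has a potential that is $O(1/r)$. Unwinding the circles over this ball, and using $\eps$ times the fibre angle as a coordinate, we get
\begin{equation}
\label{eq:outer}
g^{\mathrm{out}}=g_0+O(\eps/r).
\end{equation}
Over a ball of radius comparable to $\rho$ about $y_0\in L$, normal coordinates and a radial gauge give
\begin{equation}
\label{eq:inner}
g^{\mathrm{in}}=g_{\bR^{n-4}}+\eps^2f(y_0)^2g_X+O(\rho).
\end{equation}
In the overlap, write $Dv$ and $Dx$ for the vertical projections of $N$. Up to errors $O(r)$, we have $g_B=g_L+|Dv|^2$, $f=f(y)$, $\eps\vartheta_k=\eps\vartheta_0$ and $\eps f(y)Dx=Dv$. With \eqref{eq:ah}, this shows that
\begin{equation}
\label{eq:neck}
g^{\mathrm{out}},\ g^{\mathrm{in}}=g_L+|Dv|^2+\eps^2f(y)^2\vartheta_0^2+O(r+\eps/r).
\end{equation}
Let $\hat g_k$ be the metric on $M_k$ that equals $g^{\mathrm{in}}$ for $\rho\leq\eps^{1/2}$ and $g^{\mathrm{out}}$ for $\rho\geq2\eps^{1/2}$, with a fixed cut-off function of $r\eps^{-1/2}$ interpolating between them. The product metric in \eqref{eq:inner} is Ricci-flat, so \eqref{eq:outer}--\eqref{eq:neck} give
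\begin{equation}
\label{eq:error}
\Ric(\hat g_k)-(n-1)\hat g_k=O\bigl(\min\{\rho^{-1},\eps\rho^{-3}\}\bigr).
\end{equation}

\section{Linear theory}
\label{sec:linear}

The coordinates above, with the circles unwound where $\rho/\eps$ is large, give a local diffeomorphism from a Euclidean unit ball onto a neighbourhood of each $p\in\tM_k$. In this chart $\rho(p)^{-2}\hat g_k$ is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives. Define
\[
\|u\|_{j,\delta}=\sup_p\rho(p)^{\delta}\|u\|_{C^{j,1/2}(\text{chart at }p)},
\]
where components of $u$ are taken in $\hat g_k$-orthonormal frames. Interior Schauder estimates hold in these charts with uniform constants.

We first show that the inner model has no decaying kernel.

\begin{lemma}
\label{lem:liouville}
Let $u$ be a one-form on $\bR^m\times X$, or a symmetric two-tensor or spinor-valued one-form on $\bR^m\times X/\iota$. Suppose that $\Delta u=0$, that $u$ is bounded, and that $|u|\leq C|x|^{-1/2}$ on the end. Then $u=0$.
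\end{lemma}

\begin{proof}
The holonomy group lies in the $\SU(2)$ acting on the negative spinors $S^-$ of $X$. After complexification, each of our bundles is thus a parallel sum of copies of the trivial bundle, of $S^-$ and of $\Lambda^2_-X$. The last does not occur for one-forms. On the first two, $\Delta=\nabla^*\nabla$, so $|u|^2$ is subharmonic. By translating in $\bR^m$ and passing to a limit, we obtain a solution for which the supremum of $|u|$ is attained. The maximum principle and the decay show that this supremum is zero.

It remains to treat a section $\gamma$ of $\Lambda^2_-X$ on $\bR^m\times X/\iota$. Its codifferential along $X$ is a decaying harmonic one-form, so it vanishes by the previous case. Hence $\gamma$ is closed and coclosed along $X$. It is then bounded and harmonic along $\bR^m$, and so constant in those directions. Thus $\gamma$ is a closed anti-self-dual form on $X/\iota$.

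We claim that $\gamma$ is square integrable. The Bochner formula and the refined Kato inequality $|\nabla\gamma|^2\geq\frac32\bigl|d|\gamma|\bigr|^2$ of \cite{seaman} show that $w=|\gamma|^{1/2}$ satisfies $\Delta w\leq C|x|^{-3}w$ wherever $w>0$ on the end. For $0<a<1$, we have
\[
\Delta|x|^{-a}=a(1-a)|x|^{-a-2}+O(|x|^{-a-3}),
\]
so $|x|^{-a}$ is a strict supersolution far out. For $t>0$, the quotient of $w$ by $|x|^{-4/5}+t|x|^{-1/8}$ tends to zero at infinity, and it has no positive local maximum outside a compact set independent of~$t$. Letting $t\to0$ gives $|\gamma|\leq C|x|^{-8/5}$. The volume growth is cubic, so the claim follows.

We finish with an argument of Hitchin \cite{hitchin-l2}. The closed anti-self-dual $L^2$-forms are a unitary representation of $\SO(3)$, so it suffices to treat $\gamma$ in a finite-dimensional subrepresentation. Let $K$ be a vector field of the action. Then $\zeta=\mathcal L_K\gamma=d(K\hook\gamma)$ is coclosed and square integrable, and $K$ grows at most linearly. For a cut-off function $\chi_t=\chi(|x|/t)$,
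\[
\int\chi_t|\zeta|^2=-\int\langle d\chi_t\wedge(K\hook\gamma),\zeta\rangle\longrightarrow0\qquad\text{as }t\to\infty.
\]
So $\gamma$ is invariant. At a principal point the two-forms are $\mathfrak{so}(3)\oplus\mathfrak{so}(3)$ as a representation of the isotropy group $\bZ_2\times\bZ_2$. This has no invariant vectors, so $\gamma=0$.
\end{proof}

\begin{proposition}
\label{prop:limit}
Let $g_k$ be smooth metrics on $M_k$ with $\|g_k-\hat g_k\|_{2,1/2}=o(\eps^{1/2})$, and let $c_k\to c$ be constants. Let $u_k$ be one-forms on $\tM_k$, or symmetric two-tensors on $M_k$, or, in the setting of Lemma~\ref{lem:spin}, spinor-valued one-forms on $M_k$. Suppose that along a sequence $k\to\infty$,
\[
\sup\rho^{1/2}|u_k|=1\qquad\text{and}\qquad\|(\Delta_{g_k}-c_k)u_k\|_{0,5/2}\to0.
\]
Then a subsequence converges in $C^2$, over compact subsets of $B\setminus L$, to a non-zero smooth $\Or(2)$-invariant solution of $\Delta u=cu$ on~$P$.
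\end{proposition}

\begin{proof}
The difference $g_k-\hat g_k$ tends to zero uniformly in all the charts, so the Schauder estimates bound $\|u_k\|_{2,1/2}$. In the outer part the circles have length at most $C\eps$. The oscillation of $\rho^{1/2}u_k$ along a circle is therefore at most $C\eps/\rho$. By \eqref{eq:outer}, a subsequence converges to an $\Or(2)$-invariant solution $u$ of $\Delta u=cu$ over $B\setminus L$, with $|u|\leq r^{-1/2}$. The omitted set has codimension three, so cutting off a test section at distance $t$ from it introduces an error at most $Ct^{-2}t^{-1/2}t^3$. Thus $u$ is a distributional solution on $P$, and hence is smooth.

Choose $p_k$ with $\rho(p_k)^{1/2}|u_k(p_k)|=1$. It suffices to show that $\rho(p_k)$ is bounded below. Otherwise, after passing to a subsequence, there are two cases.

Suppose $\rho(p_k)/\eps$ is bounded. By \eqref{eq:inner}, rescaling at $p_k$ gives in the limit a non-zero solution of the kind excluded by Lemma~\ref{lem:liouville}.

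Suppose $\rho(p_k)\to0$ and $\rho(p_k)/\eps\to\infty$. Lift to $S(Q_k)$ and rescale by $\rho(p_k)$. By \eqref{eq:neck} and the bound on the oscillation, $\rho(p_k)^{1/2}u_k$ subconverges to a non-zero vector-valued harmonic function on $\bR^{n-4}\times(\bR^3\setminus\{0\})$ that is bounded by $|v|^{-1/2}$. As above, it extends harmonically over $v=0$. Its averages over large balls tend to zero, so it vanishes by the mean value property. This is again a contradiction.
\end{proof}

\begin{corollary}
\label{cor:estimate}
Assume \textup{(A2)}, and let $g_k$ be as in Proposition~\ref{prop:limit}. For large $k$, all one-forms on $\tM_k$ and all symmetric two-tensors on $M_k$ satisfy
\[
\|u\|_{2,1/2}\leq C\|(\Delta_{g_k}-2(n-1))u\|_{0,5/2}.
\]
\end{corollary}

\begin{proof}
If not, there are $u_k$ with $\|u_k\|_{2,1/2}=1$ for which the norm on the right tends to zero. By the Schauder estimates, $\sup\rho^{1/2}|u_k|$ is bounded below. Proposition~\ref{prop:limit} now contradicts (A2).
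\end{proof}

\section{Einstein metrics and Killing spinors}
\label{sec:einstein}

\begin{theorem}
\label{thm:einstein}
Assume \textup{(A1)} and \textup{(A2)}. For all large $k$, there is a metric $g_k$ on $M_k$ with
\[
\Ric(g_k)=(n-1)g_k\qquad\text{and}\qquad\|g_k-\hat g_k\|_{2,1/2}\leq C\eps^{3/4}.
\]
It has no infinitesimal Einstein deformations, and its lift to $\tM_k$ has no non-zero Killing fields.
\end{theorem}

\begin{proof}
We use the Bianchi gauge. Write $g=\hat g_k$ and $\kappa(h)=\delta_gh+\frac12d\Tr_gh$, and consider
\[
\mathcal E(h)=\Ric(g+h)-(n-1)(g+h)+\delta^*_{g+h}\kappa(h).
\]
The variation formula for the Ricci tensor \cite[1.174]{besse} gives
\[
\mathcal E(h)=\mathcal E(0)+\tfrac12(\Delta_g-2(n-1))h+\mathcal N(h),
\]
where $\mathcal N$ vanishes to second order. By \eqref{eq:error}, $\|\mathcal E(0)\|_{0,5/2}\leq C\eps^{3/4}$. Working in the charts and using $\rho\geq R_0\eps$, we have
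\[
\|\mathcal N(h)-\mathcal N(h')\|_{0,5/2}\leq C\eps^{-1/2}\bigl(\|h\|_{2,1/2}+\|h'\|_{2,1/2}\bigr)\|h-h'\|_{2,1/2},
\]
provided the norms of $h$ and $h'$ are small compared with $\eps^{1/2}$. The linear term is elliptic and self-adjoint, so by Corollary~\ref{cor:estimate} it has a uniformly bounded inverse. The contraction principle, on a ball of radius $C\eps^{3/4}$, gives a solution of $\mathcal E(h)=0$. It is smooth by elliptic regularity. Put $g_k=g+h$.

Applying $\delta+\frac12d\Tr$, for the metric $g_k$, to this equation gives $\nabla^*\nabla\kappa=\Ric(\kappa)$ for $\kappa=\kappa(h)$. Equivalently,
\[
(\Delta_{g_k}-2(n-1))\kappa=2\bigl(\Ric(g_k)-(n-1)\bigr)\kappa.
\]
Since $\|\Ric(g_k)-(n-1)g_k\|_{0,5/2}\leq C\eps^{3/4}$, Corollary~\ref{cor:estimate} gives $\|\kappa\|_{2,1/2}\leq C\eps^{1/4}\|\kappa\|_{2,1/2}$. Thus $\kappa=0$ and $g_k$ is Einstein. Infinitesimal Einstein deformations and Killing one-forms lie in the kernel of $\Delta-2(n-1)$, so the same corollary gives the last assertion.
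\end{proof}

For the rest of this section $n=7$, and $g_0$ comes from an $\Or(2)$-invariant nearly parallel $\G_2$-structure. We use the real spinor bundle $S$ of rank eight, with $Y\cdot Y=-|Y|^2$. The sign of Clifford multiplication is chosen so that the invariant unit spinor $\psi_0$ of the structure satisfies
\[
\nabla_Y\psi_0=\tfrac12Y\cdot\psi_0.
\]
Recall that $S=\bR\psi_0\oplus TP\cdot\psi_0$. For a spinor-valued one-form $\beta$ and an orthonormal frame $e_i$, put
\[
(\cD\beta)(Y)=\sum_ie_i\cdot(\nabla_{e_i}\beta)(Y),\qquad\cl\beta=\sum_ie_i\cdot\beta(e_i).
\]
On any spin seven-manifold with $\Ric=6g$, the Weitzenb\"ock formula reads
\begin{equation}
\label{eq:weitzenbock}
(\cD^2\beta)(Y)=(\nabla^*\nabla\beta)(Y)+\tfrac{21}2\beta(Y)-2\sum_iR^S(Y,e_i)\beta(e_i),
\end{equation}
where $R^S$ is the curvature of $S$. Equivalently, $\cD^2=\Delta-\frac34$.

\begin{lemma}
\label{lem:gap}
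Assume \textup{(A2)}. If $\beta$ is an $\Or(2)$-invariant spinor-valued one-form on $P$ with $\cD\beta=-\frac52\beta$ and $\cl\beta=0$, then $\beta=0$.
\end{lemma}

\begin{proof}
We sum over repeated indices. The Killing equation gives
\begin{equation}
\label{eq:killing}
\nabla^*\nabla\psi_0=\tfrac74\psi_0,\qquad 2R^S(Y,e_i)\psi_0=\bigl(e_i\cdot Y+g(e_i,Y)\bigr)\psi_0.
\end{equation}
Let $\kappa=\langle\beta,\psi_0\rangle$. Pairing \eqref{eq:weitzenbock} with $\psi_0$, and using \eqref{eq:killing} and $\cl\beta=0$, gives $\frac{25}4\kappa=\langle\nabla^*\nabla\beta,\psi_0\rangle+\frac{21}2\kappa+\kappa$. Hence
\[
\nabla^*\nabla\kappa=\langle\nabla^*\nabla\beta,\psi_0\rangle+\langle\cD\beta,\psi_0\rangle+\tfrac74\kappa=-6\kappa.
\]
So $\kappa=0$, and $\beta(Y)=T(Y)\cdot\psi_0$ for an invariant endomorphism $T$.

Let $A$ be the skew part of $T$, and let $\alpha=g(A\,\cdot,\cdot)$. In the Clifford algebra, $e_i\cdot T(e_i)=-\Tr T+2\alpha$ and $[\alpha,Y]=2A(Y)$. Thus $\cl\beta=0$ says that $\Tr T=0$ and $\alpha\cdot\psi_0=0$. As $e_i\cdot Y\cdot e_i=5Y$, the eigenvalue equation becomes
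\begin{equation}
\label{eq:first-order}
e_i\cdot(\nabla_{e_i}T)(Y)\cdot\psi_0=-5\,T(Y)\cdot\psi_0.
\end{equation}
Pairing with $\psi_0$ shows that $g(e_i,(\nabla_{e_i}T)Y)=0$. Put $(\mathring RT)(Y)=R(Y,e_i)T(e_i)$. From \eqref{eq:killing}, \eqref{eq:first-order} and $[R^S(Y,e_i),W]=R(Y,e_i)W$, we obtain
\begin{align*}
(\nabla^*\nabla\beta)(Y)&=\bigl(\nabla^*\nabla T-5T+\tfrac74T\bigr)(Y)\cdot\psi_0,\\
-2R^S(Y,e_i)\beta(e_i)&=\bigl(-2\mathring RT-T+4A\bigr)(Y)\cdot\psi_0.
\end{align*}
So \eqref{eq:weitzenbock} reduces to $\nabla^*\nabla T-2\mathring RT+4A=0$. The operator $\mathring R$ commutes with transposition, and $\nabla^*\nabla-2\mathring R=\Delta-12$ on symmetric tensors. By (A2) the symmetric part of $T$ vanishes, so $T=A$.

Differentiating $\alpha\cdot\psi_0=0$ gives $(\nabla_Y\alpha)\cdot\psi_0=-A(Y)\cdot\psi_0$. The left-hand side of \eqref{eq:first-order} equals $(\nabla_Y\alpha-Y\hook d\alpha)\cdot\psi_0$, so
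\[
(Y\hook d\alpha)\cdot\psi_0=4A(Y)\cdot\psi_0.
\]
Pair this with $A(Y)\cdot\psi_0$ and sum over $Y=e_i$. As one-forms act by skew endomorphisms,
\[
4|A|^2=-\bigl\langle\bigl(A(e_i)\wedge(e_i\hook d\alpha)\bigr)\cdot\psi_0,\psi_0\bigr\rangle=-\tfrac12\langle[\alpha,d\alpha]\cdot\psi_0,\psi_0\rangle.
\]
This is zero, because $\alpha$ is skew on spinors and annihilates $\psi_0$.
\end{proof}

\begin{theorem}
\label{thm:g2}
Let $P$ be a compact nearly parallel $\G_2$-manifold on which $\Or(2)$ acts by automorphisms, with $\SO(2)$ acting freely. Assume \textup{(A1)} for the adapted orientation, and \textup{(A2)}. Then for all large $k$, the metric $g_k$ of Theorem~\ref{thm:einstein} is induced by a nearly parallel $\G_2$-structure on~$M_k$.
\end{theorem}

\begin{proof}
Let $D$ be the Dirac operator of $g_k$ for the spin structure of Lemma~\ref{lem:spin}. Let $\chi$ be a cut-off function that vanishes for $r\leq t$ and equals one for $r\geq2t$, with $|d\chi|\leq C/t$. Regard $\chi\psi_0$ as a spinor on $M_k$. For fixed $t$ and $k\to\infty$, the quotient
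\[
\|(D+\tfrac72)(\chi\psi_0)\|_{L^2}^2\big/\|\chi\psi_0\|_{L^2}^2
\]
tends to its value on $P$, which is at most $Ct$. Hence there are eigenspinors $\psi_k$ of $D$ with eigenvalues $\lambda_k\to-\frac72$.

We drop the index $k$ from $\psi$ and $\lambda$, and write $(j\psi)(Y)=Y\cdot\psi$. The orthogonal projection of $\nabla\psi$ to $\ker\cl$ is $\nabla\psi+\frac\lambda7j\psi$. The Lichnerowicz formula gives
\begin{equation}
\label{eq:friedrich}
\|\nabla\psi+\tfrac\lambda7j\psi\|_{L^2}^2=\tfrac67\tau\|\psi\|_{L^2}^2,\qquad\text{where }\tau=\lambda^2-\tfrac{49}4.
\end{equation}
If $\tau=0$, then $\psi$ is a Killing spinor, and the conclusion follows from \cite{fkms}. Suppose instead that $\tau>0$ along a sequence $k\to\infty$.

Since $g_k$ is Einstein, commuting derivatives gives
\[
\cD\nabla\psi=\lambda\nabla\psi+3j\psi,\qquad\cD j\psi=-2\nabla\psi-\lambda j\psi.
\]
Put $\mu=-\sqrt{\lambda^2-6}$ and $a=(\lambda-\mu)/2$. Then $\beta_k=\nabla\psi+aj\psi$ satisfies
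\[
\cD\beta_k=\mu\beta_k,\qquad\cl\beta_k=(\lambda-7a)\psi.
\]
The function $\lambda-7a$ is smooth in $\lambda$ and vanishes at $-\frac72$, so $|\lambda-7a|\leq C\tau$. On the other hand, $\|\beta_k\|_{L^2}^2\geq\frac67\tau\|\psi\|_{L^2}^2$ by \eqref{eq:friedrich}. Therefore $\beta_k\neq0$ and
\begin{equation}
\label{eq:trace}
\|\cl\beta_k\|_{L^2}^2\leq C\tau\|\beta_k\|_{L^2}^2.
\end{equation}

Normalise so that $\sup\rho^{1/2}|\beta_k|=1$. As $\Delta\beta_k=(\mu^2+\frac34)\beta_k$, Proposition~\ref{prop:limit} gives a non-zero invariant limit $\beta$ on $P$, and $\cD\beta=-\frac52\beta$. The average of $\rho^{-1}$ over $M_k$ is bounded, and hence so is that of $|\beta_k|^2$. By \eqref{eq:trace} the average of $|\cl\beta_k|^2$ tends to zero, so $\cl\beta=0$. This contradicts Lemma~\ref{lem:gap}.
\end{proof}

\section{Examples and consequences}
\label{sec:examples}

Let $\Sigma$ be the blow-up of $\CP^2$ in four real points in general position. Its automorphism group is the symmetric group $S_5$, which acts faithfully on $H^2(\Sigma)$ \cite[\S8.5]{dolgachev}. It has $H^1(\Sigma,T\Sigma)=0$, and complex conjugation acts on $H^2(\Sigma)$ as $-1$. There is a K\"ahler-Einstein metric on $\Sigma$ with Einstein constant $8$ \cite{tian}. This metric is unique \cite{bando-mabuchi}, and so is invariant under conjugation.

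Give $Z=\CP^1\times\Sigma$ the product metric with $\Ric=8g_Z$ and K\"ahler form $\omega$. Let $P$ be the unit circle bundle of the canonical bundle $K_Z$. It is simply connected, as $K_Z$ has degree $-1$ on an exceptional curve. It carries the Sasaki-Einstein metric $g_0=g_Z+\eta^2$, where $d\eta=2\omega$, and the normalised tautological $(3,0)$-form satisfies $d\Omega=4i\eta\wedge\Omega$ \cite{boyer-galicki}. The Reeb field $\xi$ has period $\pi/2$. As in \cite{russo-swann}, a nearly parallel $\G_2$-structure is given by
\[
\varphi=\eta\wedge\omega+\operatorname{Re}\Omega,\qquad\star\varphi=\tfrac12\omega^2-\eta\wedge\operatorname{Im}\Omega.
\]

The action of $\SO(3)$ on $\CP^1$ lifts to $K_Z$ and preserves $\varphi$. It makes $P$ a principal $\SO(3)$-bundle over $\Sigma$. Let $\SO(2)$ be the stabiliser of $0\in\CP^1$. Complex conjugation of $Z$ lifts to an involution $s$ of $P$ with $s^*\eta=-\eta$, $s^*\omega=-\omega$ and $s^*\Omega=\overline\Omega$. Thus $s$ preserves $\varphi$, and together with $\SO(2)$ it generates an action of $\Or(2)$.

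The fixed set of $s$ is a double cover both of $\mathbb{RP}^1\times\Sigma(\bR)$ and of $L$, so $L$ has dimension three. The quotient $B$ is an $S^2$-bundle over $\Sigma$. It is simply connected and has $H^3(B,\bZ)=0$, so (A1) holds for the adapted orientation.

\subsection{Non-degeneracy}

We say that a complex form $\gamma$ on $P$ has \emph{charge} $q$ if $\mathcal L_\xi\gamma=iq\gamma$. Charges lie in $4\bZ$.

\begin{lemma}
\label{lem:spectrum}
\begin{enumerate}
\item Every non-zero eigenvalue of the Hodge Laplacian of $Z$ is at least $16$.
\item Let $\gamma\neq0$ be a coclosed form on $P$ of charge $q$, with $\Delta\gamma=\mu\gamma$. Then $q^2\leq\mu$. If $q^2=\mu>0$, then $\xi\hook\gamma=0$ and $d\gamma=iq\,\eta\wedge\gamma$.
\end{enumerate}
In particular, closed or coclosed eigenforms on $P$ with eigenvalue less than $16$ are invariant under~$\xi$.
\end{lemma}

\begin{proof}
On a compact K\"ahler-Einstein manifold with $\Ric=8g$, the non-zero eigenvalues on functions are at least $16$, by the Lichnerowicz--Matsushima estimate. The same holds on coclosed one-forms $\kappa$, since $\langle(\Delta-2\Ric)\kappa,\kappa\rangle_{L^2}$ is a positive multiple of $\|\delta^*\kappa\|_{L^2}^2$. In real dimension at most four, $d$ and the Hodge star reduce all non-zero eigenvalues on forms to these two cases. The eigenvalues of $Z$ are sums of those of its factors, which proves~(1).

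For (2), Cartan's formula gives $iq\|\gamma\|_{L^2}^2=\langle d\gamma,\eta\wedge\gamma\rangle_{L^2}$, and $\|d\gamma\|_{L^2}^2=\mu\|\gamma\|_{L^2}^2$. Now apply the Cauchy--Schwarz inequality. The statement for closed forms follows by taking Hodge stars.
\end{proof}

\begin{proposition}
\label{prop:rigid}
The Killing fields of $P$ are $\mathfrak{so}(3)\oplus\bR\xi$, and $P$ has no infinitesimal Einstein deformations. Moreover, \textup{(A2)} holds.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:spectrum}, a function on $P$ with eigenvalue $12$ descends to $Z$ and is zero. So a one-form with eigenvalue $12$ is coclosed, and is therefore dual to a Killing field. By the same lemma every Killing field commutes with $\xi$, so it projects to a Killing field of $Z$. As $\Sigma$ has no holomorphic vector fields, this gives the first claim. The $\SO(2)$-invariant Killing fields are spanned by $U$ and $\xi$, and $s$ reverses both. Hence (A2) holds for one-forms.

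On an Einstein manifold $\Delta$ commutes with trace and divergence. An invariant symmetric tensor with eigenvalue $12$ is thus trace-free and divergence-free, so it is an infinitesimal Einstein deformation. It remains to show that there are none.

Alexandrov \& Semmelmann \cite[\S6]{alexandrov-semmelmann} identify the infinitesimal Einstein deformations of a compact nearly parallel $\G_2$-manifold with the sum of three spaces of three-forms. Each consists of forms $\gamma$ with
\begin{equation}
\label{eq:27}
\gamma\wedge\varphi=0=\gamma\wedge\star\varphi,
\end{equation}
and the three spaces are cut out respectively by the equations
\[
\star d\gamma=-4\gamma,\qquad\star d\gamma=2\gamma,\qquad dd^*\gamma=8\gamma.
\]

We first show that any such $\gamma$ is invariant under $\xi$. In the last two cases this is Lemma~\ref{lem:spectrum}. In the first, $\gamma$ has components of charges $0$ and $\pm4$ only, and each solves the same differential equation. The component $\gamma_4$ is horizontal and has $d\gamma_4=4i\eta\wedge\gamma_4$. It has the same charge as $\Omega$, so it is a covariantly closed three-form on $Z$ with values in $K_Z^{-1}$. Applying $d$ again shows that it is primitive, and $\star d\gamma_4=-4\gamma_4$ becomes $\star_Z\gamma_4=i\gamma_4$. On primitive three-forms of type $(p,q)$ we have $\star_Z=i^{p-q}$, so $\gamma_4$ has type $(2,1)+(0,3)$. By comparing types, both parts are covariantly closed. They are eigenforms of $\star_Z$, and so are also coclosed. They are thus harmonic representatives of classes in
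\[
H^{2,1}(Z,K_Z^{-1})=H^1(Z,TZ)\qquad\text{and}\qquad H^3(Z,K_Z^{-1}).
\]
The first group vanishes by the K\"unneth formula, and the second by Kodaira's theorem. Hence $\gamma_4=0$, and $\gamma_{-4}=\overline{\gamma_4}=0$.

Now write $\gamma=a+\eta\wedge b$, with $a$ and $b$ real forms on $Z$. The flow of $\xi$ fixes $\gamma$ and rotates $\Omega$, so \eqref{eq:27} holds for all phases of $\Omega$. This gives $a\wedge\omega=0$, $b\wedge\Omega=0$ and $b\wedge\omega^2=0$. Thus $a$ is primitive, and $b$ is a primitive $(1,1)$-form, so $\star_Zb=-\omega\wedge b$. We have
\[
d\gamma=da-2\,{\star_Zb}-\eta\wedge db,\qquad\star\gamma=\star_Zb-\eta\wedge\star_Za.
\]
Suppose $\star d\gamma=\lambda\gamma$, with $\lambda=-4$ or $2$. Then $da=(\lambda+2)\,{\star_Zb}$ and $db=\lambda\,{\star_Za}$. So $b$ is coclosed and $\Delta b=\lambda(\lambda+2)b=8b$. Lemma~\ref{lem:spectrum} gives $b=0$, and then $a=0$.

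Suppose $dd^*\gamma=8\gamma$. Then $db=0$ and $da=2\,{\star_Zb}$. So $\star_Zb$ is exact and coclosed, and $b=0$. As $a$ is primitive, its codifferentials on $P$ and $Z$ agree. Hence $\Delta a=8a$ on $Z$, and $a=0$.
\end{proof}

Theorem~\ref{thm:g2} now applies, for any choice of $\Lambda$ in \eqref{eq:Q0}. With Lemma~\ref{lem:pi1} and Theorem~\ref{thm:einstein} it gives the following.

\begin{corollary}
\label{cor:examples}
For all large $k$, the manifold $\tM_k$ is a compact simply connected nearly parallel $\G_2$-manifold with finite isometry group. \qed
\end{corollary}

\subsection{Isometries}

We use the freedom in $\Lambda$ to remove the finite symmetries. Let $\Gamma$ be the group of those isometries of $B$ that preserve $L$ and are induced by $\SO(2)$-equivariant isometries of~$P$.

\begin{lemma}
\label{lem:generic}
One can choose $\Lambda$ so that no non-trivial element of $\Gamma$ fixes $c_1(Q_0)\in H^2(B\setminus L,\bQ)$.
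\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rigid}, an isometry of $P$ takes $\xi$ to $\pm\xi$ and permutes the $\SO(3)$-orbits. So it induces isometries of $Z$ and $\Sigma$, both holomorphic or both antiholomorphic. This gives a homomorphism $\Gamma\to S_5\times\bZ_2$. The target acts faithfully on $H^2(\Sigma,\bQ)$, since $S_5$ acts faithfully and fixes the canonical class.

An element of the kernel is induced by the flow of $\xi$. It fixes the points of $L$ lying over $\{0\}\times\Sigma(\bR)$. At such a point it acts trivially on $T\Sigma$ and rotates the tangent plane of the fibre $S^2$, which meets $TL$ in a line. If it is non-trivial, this rotation must be a half-turn. It then reverses the orientation of the linking sphere, on which $Q_0$ has degree two, so it does not fix $c_1(Q_0)$. This also shows that $\Gamma$ is finite.

The map $H^2(\Sigma,\bQ)\to H^2(B\setminus L,\bQ)$ is injective. Twisting $\Lambda$ by a line bundle of class $a\in H^2(\Sigma,\bZ)$ adds $2a$ to $c_1(Q_0)$. Each element of $\Gamma$ outside the kernel fixes the new class only when $a$ lies in a proper affine subspace. Choose $a$ outside these finitely many subspaces.
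\end{proof}

\begin{proposition}
\label{prop:isometries}
For $\Lambda$ as in Lemma~\ref{lem:generic} and $k$ large, the isometry group $G_k$ of $\tM_k$ is $\{1,\iota\}$.
\end{proposition}

\begin{proof}
The curvature of $g_k$ is at most $C\rho^{-2}$. For some $c>0$, it is at least $c\eps^{-2}$ at a point of each fibre $X$. So $\rho$ is uniformly comparable to $\eps$ plus the distance to the set where the curvature is at least $c\eps^{-2}$. Hence isometries change $\rho$ by at most a bounded factor.

Over a small ball $V\subset B\setminus L$, the manifold $\tM_k$ is $V\times S^1$. On the cover $V\times\bR$ the metrics $g_k$ converge in $C^2$ to $g_0$, and the deck group is generated by the flow of $U$ for time $2\pi\eps$. An isometry and its inverse both map sufficiently small sets of this form into others. So they take a fibre to a loop that is locally homotopic to a fibre, up to sign. A point of $S(Q_k)$ is a point of $S(Q_k)/\sigma$ together with an orientation of its fibre. Thus $G_k$ acts on an open subset of $S(Q_k)$, commuting with $\sigma$ and preserving the local class of the oriented fibre. For large $k$, this subset contains the part over any given compact set in $B\setminus L$. Let $\pi$ be the projection to~$B$.

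Take any sequence $F_k\in G_k$. The lifts to the sets $V\times\bR$ are isometries commuting with the deck groups, so they subconverge in $C^1$ to local isometries of $g_0$ that preserve $U$. As $P$ is compact, simply connected and real analytic, a local isometry extends to a global one. Since $B\setminus L$ is connected, there is therefore a $\Phi\in\Gamma$ such that $\pi F_k$ approaches $\Phi\pi$ in $C^1$ over compact subsets of $B\setminus L$. Over the complement of a small tubular neighbourhood of $L$, the map $F_k$ is then homotopic to one that covers $\Phi$ and has degree one on the fibres. So $\Phi$ fixes $c_1(Q_k)$. It also fixes $c_1(P)$, hence $c_1(Q_0)$, and so $\Phi=1$.

It follows that for large $k$, the maps $\pi F$ with $F\in G_k$ are all $C^1$-close to~$\pi$. Embed $B$ in a Euclidean space, equivariantly for $\sigma$, then average these maps and project back to $B$. This gives a $G_k$-invariant, $\sigma$-equivariant map that is $C^1$-close to $\pi$. Over the connected set $\{r\geq r_0\}$ it is a bundle of oriented circles. The finite group $G_k$ acts on each circle preserving the orientation, so the rotation number is a homomorphism $G_k\to\bR/\bZ$ independent of the circle. It is injective, because an element of its kernel is the identity on an open set. Finally, $\sigma$ commutes with $G_k$ and reverses the orientations, so each rotation number equals its negative. Thus $G_k$ has order at most two.
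\end{proof}

\subsection{Topology}

\begin{proposition}
\label{prop:topology}
The manifolds $\tM_k$ realise infinitely many homotopy types.
\end{proposition}

\begin{proof}
Use coefficients in $\bZ[\frac12]$, and let superscripts $\pm$ denote eigenspaces of $\sigma$. Collapsing the core of each fibre of $\cX_k$ gives a map $M_k\to B/\sigma$. Its fibres are circles away from $L$. Over $L$ they are homotopy equivalent to $X/\iota\simeq\mathbb{RP}^2$, which is acyclic for these coefficients. As $\sigma$ fixes $L$, we have $H_c^*(B\setminus L)^-=H^*(B)^-$. The Leray spectral sequence therefore gives an exact sequence
\[
H^2(B)^-\xrightarrow{\ e_k\ }H^4(B)^+\longrightarrow H^4(M_k)\longrightarrow H^3(B)^-=0.
\]
Here $e_k$ is the product of compactly supported classes with the Euler class $2kc_1(P)+2c_1(Q_0)$.

The rational cohomology of $B$ is generated by $H^2(\Sigma)$ and $c_1(P)$, on which $\sigma$ acts as $-1$. So $H^2(B)^-=H^2(B)$ and $H^4(B)^+=H^4(B)$ are both free of rank six. The hard Lefschetz theorem on $Z$ gives $b_3(P)=0$. By the Gysin sequence of $P\to B$, the product with $c_1(P)$ is then injective on $H^2(B)$. Hence $\det e_k$ is a polynomial in $k$ of degree six.

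Infinitely many odd primes divide the non-zero values of such a polynomial at large integers. Each of them occurs as torsion in some $H^4(M_k)$, and this group is a direct summand of $H^4(\tM_k)$. A single compact manifold has torsion at only finitely many primes.
\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
Choose $\Lambda$ as in Lemma~\ref{lem:generic}, and take $k$ large. By Proposition~\ref{prop:rigid} and Theorem~\ref{thm:g2}, the manifold $M_k$ is nearly parallel. By Lemma~\ref{lem:pi1}, its universal cover is $\tM_k$. Part (1) is Proposition~\ref{prop:isometries}, since every isometry of $M_k$ lifts. If the cone over $\tM_k$ had holonomy smaller than $\Spin(7)$, then $\tM_k$ would be Sasaki-Einstein by \cite{bar}, and would have a Killing field. The holonomy of the cone over $M_k$ contains that of its cover and lies in $\Spin(7)$, so (2) follows. Part (3) is contained in Theorem~\ref{thm:einstein}, and part (4) is Proposition~\ref{prop:topology}.
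\end{proof}

\end{document}
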